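\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}\def\D{\mathbb D}
\def\cM{\mathcal M}\def\cT{\mathcal T}\def\cX{\mathcal X}\def\cS{\mathcal S}
\def\cJ{\mathcal J}\def\cV{\mathcal V}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cF{\mathcal F}\def\one{\mathbf 1}\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The Schr\"odinger conjecture for long-range operators]{The Schr\"odinger Conjecture for Quasi-Periodic Long-Range Operators: Asymptotic Velocities and the Converse of Subordinacy}
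\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that bounded solutions describe the absolutely continuous spectrum of one-frequency quasi-periodic long-range operators exactly. For every phase and almost every energy, the multiplicity of this spectrum equals the dimension of the space of bounded solutions. The range may be infinite, the coefficients may be matrices, and no smallness or hyperbolicity is assumed. The result holds for analytic operators at every irrational frequency, and for finitely smooth operators with polynomially decaying hopping at Diophantine frequencies.

This gives the converse of the subordinacy theorems of Wang, Xu and Zhou in the one-frequency setting. In particular, purely absolutely continuous spectrum on a strip forces partial hyperbolicity with bounded center at almost every energy. For infinite range we give a criterion for purity, together with its converse.

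The proof builds a finite-dimensional center bundle out of the spectral measure, using the two asymptotic velocities of the operator in the irrational rotation algebra.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the quasi-periodic long-range operators
\begin{equation}\label{L}
(L_xu)_n=\sum_{k\in\Z}w_ku_{n+k}+v(x+n\alpha)u_n,\qquad x\in\T=\R/\Z,
\end{equation}
and, more generally, self-adjoint operators on $\ell^2(\Z,\C^m)$ of the form
\begin{equation}\label{H}
(H_xu)_n=\sum_{k\in\Z}h_k(x+n\alpha)u_{n+k},\qquad h_k:\T\to{\rm M}(m,\C).
\end{equation}
The class \eqref{H} contains the Schr\"odinger operators on strips and is closed under Aubry duality. Throughout, we assume \emph{one} of the following conditions.
\begin{itemize}
\item[(A)] $\alpha$ is irrational, and $\sum_{k,l}e^{c(|k|+|l|)}\|\hat h_k(l)\|<\infty$ for some $c>0$.
\item[(B)] $\inf_{n\ge1}n^\tau\|n\alpha\|_\T>0$ for some $\tau\ge1$, and $\sum_{k,l}(1+|k|+|l|)^s\|\hat h_k(l)\|<\infty$ with $s=4\tau+8$.
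\end{itemize}
For example, \eqref{L} satisfies (B) for almost every $\alpha$ if $w_k=O(|k|^{-14})$ and $v\in C^{14}$.

\subsection{Bounded solutions and absolutely continuous spectrum}
For a Schr\"odinger operator on $\Z$, subordinacy theory \cite{GP,Si} shows that bounded solutions produce absolutely continuous spectrum. The converse is known as the \emph{Schr\"odinger conjecture}: solutions should be bounded at almost every energy in the essential support of the absolutely continuous spectrum. Averaged versions hold in general \cite{LS}, but Avila \cite{A} disproved the conjecture, even for ergodic potentials.

It does hold for one-frequency Schr\"odinger operators. This follows from the work of Avila--Krikorian \cite{AK}, Fayad--Krikorian \cite{FK} (smooth potentials, Diophantine frequencies) and Avila--Fayad--Krikorian \cite{AFK} (analytic potentials, all irrational frequencies). Their proofs use Kotani theory and the dynamics of ${\rm SL}(2,\R)$ cocycles.

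Wang, Xu and Zhou \cite{WXZ} developed subordinacy theory for long-range operators. For finite range, they proved that the spectrum is purely absolutely continuous wherever the cocycle is partially hyperbolic with bounded center. For infinite range, extending \cite{KL}, they proved that bounded solutions give absolutely continuous spectrum. Their work raises three questions. Are these sufficient conditions also necessary? What determines the multiplicity? What replaces the purity criterion when there is no cocycle?

Finite-dimensional center dynamics for infinite range has been constructed in two analytic situations. Li, Wang, You and Zhou \cite{LWYZ} treat small potentials. Ge and Jitomirskaya \cite{GJ1} treat the cosine potential, that is, duals of Schr\"odinger operators. For Diophantine $\alpha$ they also prove that this center is reducible at almost every supercritical energy in the spectrum \cite{GJ2}. On the cocycle side, almost reducibility in higher rank is studied in \cite{IM} and in work of Pan discussed in \cite[\S1.4]{GJ2}. We answer the three questions for all operators satisfying (A) or (B).

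\subsubsection{The Schr\"odinger conjecture for infinite-range operators}
\begin{theorem}\label{main}
There is a measurable function $r:\R\to\{0,1,2,\dots\}$ with the following property. For \textbf{every} $x\in\T$ and Lebesgue almost every $E$, the multiplicity of the absolutely continuous spectrum of $H_x$ at $E$ is $2r(E)$, and
\[
\dim\{u\in\ell^\infty(\Z,\C^m):H_xu=Eu\}=2r(E).
\]
In particular, the energies with a nonzero bounded solution form an essential support of the absolutely continuous spectrum.
\end{theorem}

The bounded solutions come from a center bundle, which exists at every coupling. Put $(Tu)_n=u_{n+1}$ and $\langle n\rangle=1+|n|$, and let $\cX$ be the Hilbert space with norm $\|u\|_\cX^2=\sum\langle n\rangle^{-8}|u_n|^2$.

\begin{theorem}\label{center}
For almost every $E$ there is a $C^2$ family $\cS_E(x)\subset\cX$, $x\in\T$, of $2r(E)$-dimensional spaces of solutions of $H_xu=Eu$, with $T\cS_E(x)=\cS_E(x+\alpha)$. In a suitable continuous frame, $T$ acts on $\cS_E$ by a cocycle with values in ${\rm U}(r(E))\times{\rm U}(r(E))$. Moreover, the density at $E$ of the absolutely continuous spectral measure of $H_x$ at any site agrees, for almost every $x$, with a continuous function of $x$.
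\end{theorem}

\begin{rem}
\begin{enumerate}
\item On a strip, the multiplicity is the number of vanishing Lyapunov exponents \cite{KS}. We allow the other exponents to be nonzero, and we do not assume that the Oseledets splitting is dominated. Localized and extended states may coexist at the same energies.
\item Exceptional energies do occur, for instance at band edges, and we make no claim about singular spectrum carried by them. We have not optimized $s$.
\end{enumerate}
\end{rem}

\subsubsection{Purity and partial hyperbolicity}
Let $\cF_x$ be the set of real $E$ such that $(H_x-E)u=\phi$ has a bounded solution for every finitely supported $\phi$.

\begin{theorem}\label{pure}
For every $x$, the operator $H_x$ is purely absolutely continuous on $\cF_x$. Conversely, suppose that $H_x$ is purely absolutely continuous on a Borel set $I$ for almost every $x$. Then the following hold for almost every $E\in I$.
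\begin{enumerate}
\item $E\in\cF_x$ for all $x$.
\item If $(H_xu)_n=Cu_{n+1}+V(x+n\alpha)u_n+C^*u_{n-1}$ with $C$ invertible, then the Schr\"odinger cocycle at $E$ is partially hyperbolic, its center is $\cS_E$, and its iterates are uniformly bounded on the center.
\end{enumerate}
\end{theorem}

As in \cite{WXZ}, any of the three invariant bundles may be trivial. Part (2) says that the hypothesis of \cite[Theorem 1.1]{WXZ} is necessary, up to a null set of energies.

\subsection{Application: Aubry duality}
Let $\widehat H$ be the Aubry dual of $H$ (see Section \ref{alg}). For \eqref{L} it has hopping $\hat v_k$ and potential $\sum w_ke^{-2\pi ikx}$. The two operators have the same spectrum $\Sigma$.

\begin{coro}\label{dual}
Up to a null set, $\Sigma$ is the union of the essential supports of the absolutely continuous spectra of $H$ and $\widehat H$. At almost every $E\in\Sigma$, one of the two operators has nonzero bounded solutions for all phases.
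\end{coro}

\subsection{Difficulties and ideas of the proof}
There are three difficulties. No transfer matrix is available, and under (B) even exponential weights are not allowed. Localized states at the same energy can destroy domination. Finally, in higher rank the resonances are not described by one rotation number.

\subsubsection{Velocities in place of Lyapunov exponents}
The operator has two asymptotic velocities, $Q_1$ in position and $Q_2$ in the dual position. Such operators are familiar from quantum transport \cite{BGS,K,GK}. We prove an uncertainty inequality which shows that $(Q_1,Q_2)$ takes finitely many values at almost every energy, all of them nonzero. This is where we need a single frequency.

\subsubsection{Green's functions in place of dominated splittings}
The velocities determine the complex directions in which a truncation of $H-E$ becomes invertible. The inverses are analogues of Faddeev's Green's functions \cite{Fa}. Their jumps are \emph{signed} spectral densities, right-moving minus left-moving. Each jump can be computed from two opposite sides, and this forces it to be smooth in the phase. Its range is a piece of the center bundle.

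\subsubsection{Separating the two directions of motion}
It remains to show that the right- and left-moving subspaces depend continuously on the phase. We start from a Lebesgue point, as in \cite{AK}, and follow the invariant splittings of the iterates at the denominators of $\alpha$, in the spirit of \cite{AFK}. Only collisions between multipliers of opposite current matter, and Green's formula shows that they are rare.

\subsection{Outline of the paper}
Section \ref{pre} fixes notation. Section \ref{vel} studies the velocities, and Section \ref{green} constructs the center bundle. Theorem \ref{center} is proved in Section \ref{bdd}, and the remaining results in Section \ref{all}.

\section{Preliminaries}\label{pre}
Inner products are linear in the second variable.

\subsection{Covariant operators}\label{alg}
Let $\cM$ be the von Neumann algebra of essentially bounded measurable families $B=(B_x)$ of operators on $\ell^2(\Z,\C^m)$ with $B_{x+\alpha}=TB_xT^{-1}$. It has the faithful trace $\cT(B)=\int\tr B_x(0,0)\,dx$ and the norms $\|B\|_p=\cT(|B|^p)^{1/p}$. On bounded sets, convergence in $\|\cdot\|_2$ is strong convergence on $L^2(\T,\ell^2)$. For any covariant kernel we define Fourier coefficients $\hat B(k)$, $k\in\Z^2$, by
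\[
B_x(n,n+k_1)=\sum_{k_2}\hat B(k)e^{2\pi ik_2(x+n\alpha+k_1\alpha/2)}.
\]
Thus $B=\sum\hat B(k)W_k$, where the $W_k$ are unitaries with $W_kW_{k'}=e^{\pi i\alpha(k_1k_2'-k_2k_1')}W_{k+k'}$. For $g\in{\rm SL}(2,\Z)$, the map $W_k\mapsto W_{gk}$ extends to a trace-preserving automorphism of $\cM$. Aubry duality is the case $gk=(k_2,-k_1)$.

Multiplication of $\hat B(k)$ by $e^{i\xi\cdot k}$, $\xi\in\R^2$, is a trace-preserving automorphism $\gamma_\xi$. Its generators are $\partial_1B=i[B,X]$, where $X$ is the position operator, and $\partial_2B=\frac1{2\pi}\frac{d}{dx}B$. For $y\in\R^2$ we write $B[y]=\sum e^{-y\cdot k}\hat B(k)W_k$ when the series converges absolutely.

\subsection{Denominators}
Let $q_j$ be the denominators of the convergents of $\alpha$. Then $\|q_j\alpha\|_\T<1/q_{j+1}$ and $q_{j+2}\ge2q_j$. In case (B), $q_{j+1}\le Cq_j^\tau$. For $q=q_j$, the points $n\alpha$, $0\le n<q$, are $\frac1{2q}$-separated and $\frac2q$-dense in $\T$. Hence, for $\varphi\ge0$,
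\begin{equation}\label{DK}
\sum_{0\le n<q}\varphi(x+n\alpha)\le2q\int\varphi+\int|\varphi'|.
\end{equation}
Fix a Schwartz function $\varrho\ge0$ on $\R^2$ with integral one, such that $\int\varrho(\xi)e^{i\xi\cdot t}d\xi=0$ for $t\notin[-1,1]^2$. For an integer $\Lambda\ge1$ put $B^{(\Lambda)}=\int\varrho(\xi)\gamma_{\xi/(\Lambda q)}(B)\,d\xi$. This operation increases neither $\|\cdot\|$ nor $\|\cdot\|_2$.

\begin{lemma}\label{bern}
$\|B^{(\Lambda)}\|\le C\Lambda\sqrt q\,\|B\|_2$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
The operator $F=B^{(\Lambda)}$ has band width at most $\Lambda q$. So $\|F_x\|^2$ is at most three times the supremum of the squared Hilbert--Schmidt norms of blocks of $2\Lambda q$ consecutive rows. Each of these is a Birkhoff sum of length $2\Lambda q$ of $\varphi(x)=\tr(FF^*)_x(0,0)$. This is a nonnegative trigonometric polynomial of degree at most $2\Lambda q$ and mean $\|F\|_2^2$. Apply \eqref{DK} and Bernstein's inequality in $L^1$.
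\end{proof}

\subsection{Current and spectral densities}
Let $\chi_n=\one_{[n,\infty)}$ and $J_x=i[H_x,\chi_0]$. Since $\sum\langle k\rangle^9\|h_k\|_{C^2}<\infty$, the map $x\mapsto J_x$ is $C^2$ with values in the trace class operators $\cX\to\cX^*$. The \emph{current} $\cJ_x(u,u')=2\pi\langle u,J_xu'\rangle$ is the long-range Wronskian (compare \cite{WXZ,GJ2}). If $u,u'\in\cX$ are solutions at real energies $E,E'$, then
\begin{equation}\label{Green}
\cJ_x(u,u')-\cJ_{x+n\alpha}(T^nu,T^nu')=2\pi i(E-E')\sum_{0\le a<n}\langle u_a,u'_a\rangle .
\end{equation}
Covariance and the identity $\sum_n(\chi_0(n+k)-\chi_0(n))=k$ give
\begin{equation}\label{flux}
\cT(B\,\partial_1H)=\int\Tr(B_xJ_x)\,dx,\qquad B\in\cM.
\end{equation}

If $B\in\cM$ commutes with $H$, let $B_x^E(n,n')$ be the Lebesgue density at $E$ of the measure $I\mapsto(B_x\one_I(H_x))(n,n')$. For $B=1$ we write $\rho_x^E$. For each $x$ and almost every $E$, the kernel $\pi\rho_x^E$ is the limit of $\Im(H_x-E-i\e)^{-1}$ as $\e\downarrow0$, and its rank is the multiplicity of the absolutely continuous spectrum.

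Put $[u]^2=\sup_{L\ge1}L^{-1}\sum_{|n|\le L}|u_n|^2$. The sets $\{[u]\le R\}$ are compact in $\cX$. Let $\psi_L$ equal $1$ on $[-L,L]$, vanish outside $[-2L,2L]$, and be linear in between. Summing over the hopping distance gives
\begin{equation}\label{cut}
\|[H_x,\psi_L]u\|\le CL^{-1/2}[u].
\end{equation}
The first part of the next lemma is the argument of \cite{KL,WXZ}.

\begin{lemma}\label{KLlem}
Let $\phi$ be finitely supported, let $f(L)=\Im\langle\phi,(H_x-E-i/L)^{-1}\phi\rangle$, and let $[u]<\infty$.
\begin{enumerate}
\item If $(H_x-E)u=0$, then $|\langle u,\phi\rangle|^2\le C[u]^2f(L)$ for large $L$.
\item If $(H_x-E)u=\phi$, then $f(L)$ is bounded as $L\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=(H_x-E-i/L)^{-1}\phi$, so that $\|w\|^2=Lf(L)$. For large $L$,
\[
\langle u,\phi\rangle=\langle\psi_L(H_x-E)u,w\rangle+\langle[H_x,\psi_L]u+iL^{-1}\psi_Lu,w\rangle .
\]
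By \eqref{cut}, the last term has modulus at most $C[u]f(L)^{1/2}$. The first term on the right is zero in case (1), and has modulus at least $f(L)$ in case (2).
\end{proof}

\section{Asymptotic velocities}\label{vel}

\subsection{Velocities and spectral types}
For $a=1,2$ let $Q_a^t=t^{-1}\int_0^te^{it'H}\partial_aH\,e^{-it'H}dt'$. By the mean ergodic theorem, $Q_a^t\to Q_a$ in $\|\cdot\|_2$ as $t\to\pm\infty$. The limit $Q_a\in\cM$ is self-adjoint and commutes with $H$. Also $\cT(BQ_a)=\cT(B\,\partial_aH)$ whenever $B$ commutes with $H$.

\begin{prop}\label{Qprop}
\begin{enumerate}
\item $Q_1$ and $Q_2$ commute.
\item For almost every $x$, $\one(Q_1\ne0)_x$ is the projection onto the absolutely continuous subspace of $H_x$.
\item Let $p,p'\le\one(Q_1\ne0)$ be spectral projections of $Q=(Q_1,Q_2)$. Then for almost every $(x,E)$,
\begin{equation}\label{repro}
2\pi\,p_x^EJ_x(p')_x^E=(p\sgn(Q_1)p')_x^E .
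\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
(1) Put $U_t(\xi)=e^{itH}\gamma_{\xi/t}(e^{-itH})$. Up to an error $O(1/t)$ it equals $Y(1)$, where
\[
Y'(b)=-ie^{ibtH}(\xi\cdot\partial H)e^{-ibtH}Y(b),\qquad Y(0)=1.
\]
The primitive of $b\mapsto e^{ibtH}(\xi\cdot\partial H)e^{-ibtH}-\xi\cdot Q$ tends to zero in $\|\cdot\|_2$, uniformly on $[0,1]$. Integrating the derivative of $e^{ib\xi\cdot Q}Y(b)$ by parts gives $U_t(\xi)\to e^{-i\xi\cdot Q}$ in $\|\cdot\|_2$. Passing to the limit in $U_t(\xi+\xi')=U_t(\xi)\gamma_{\xi/t}(U_t(\xi'))$ proves (1).

(2) We use the theorem of Carey and Pincus \cite{CP}: a bounded self-adjoint operator $S$ with purely singular spectrum is a trace class perturbation of an operator with an orthonormal eigenbasis. Computing in that basis, we see that $\Tr[S,Y]=0$ whenever $Y$ is bounded and $[S,Y]$ is trace class. Let $B$ be the product of $\one(\pm Q_1>0)$ and the singular projection of $H$. Then $\Tr(B_xJ_x)=i\Tr[B_xH_xB_x,B_x\chi_0B_x]=0$. By \eqref{flux}, $\cT(BQ_1)=0$, so $B=0$.

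For the other inclusion we use Guarneri's argument \cite{Gu}. The limit of $U_t(\xi_1,0)$ shows that $e^{itH}f(X/t)e^{-itH}\to f(Q_1)$ strongly for bounded continuous $f$. Let $\phi\in L^2(\T,\ell^2)$ lie in $\ker Q_1$, and suppose that the spectral measures of the $\phi_x$ have uniformly bounded densities. By Plancherel's theorem, $\int_\R|(e^{-itH_x}\phi_x)_n|^2dt\le C$ for all $n$. Therefore
\[
\frac1L\int_0^L\|\one(|X|\le\e L)e^{-itH}\phi\|^2dt\le C(\e+1/L).
\]
The left side tends to $\|\phi\|^2$ for each $\e>0$, so $\phi=0$. Such vectors are dense in the absolutely continuous part of $\ker Q_1$.

(3) On the range of $\one(Q_1\ne0)$, the operator $e^{itH}\chi_0e^{-itH}$ tends strongly to $\one(\pm Q_1>0)$ as $t\to\pm\infty$. Hence $\int_\R\langle e^{-itH}\phi,Je^{-itH}\phi'\rangle dt=\langle\phi,\sgn(Q_1)\phi'\rangle$ on that range. Take standard basis vectors $e,e'$, and a measurable set $S\subset\T\times\R$ on which their spectral densities are bounded. Use $\phi_x=\one_{S_x}(H_x)p_xe$ and $\phi'_x=\one_{S_x}(H_x)p'_xe'$. The entries of $J_x$ are summable, so Plancherel's theorem turns the identity into the $(e,e')$ entry of \eqref{repro}, integrated over $S$. Since $S$ is arbitrary, \eqref{repro} follows.
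\end{proof}

\subsection{Typical energies}
Let $\cN(I)=\cT(\one_I(H))$ be the density of states. Disintegrate the joint distribution of $(H,Q)$ under $\cT$, and write its part over the absolutely continuous component of $\cN$ as $\omega_E(d\nu)\,dE$.

Fix a countable $*$-ring $\cM_0\subset\cM$ containing the constant matrices over $\mathbb Q(i)$, the elements $W_k$, $\partial_aH$, $Q_a$, $Q_a^t$ ($t\in\mathbb N$), and $\one_D(Q)$ for all rational open discs $D$. For $B\in\cM_0$, let $\cT_E(B)$ be the density of the measure $I\mapsto\cT(B\one_I(H))$. We call $E$ \emph{typical} if the following hold.
\begin{itemize}
\item[(T1)] $E$ is a Lebesgue point of each of these measures, and $\cT(B(H-E+i\e)^{-1})$ has a finite limit $\mathcal R_E(B)$ as $\e\downarrow0$.
\item[(T2)] $\cT_E(f(Q))=\int f\,d\omega_E$ for all rational polynomials $f$ in $\nu_1,\nu_2$ and the $\one_D$.
\item[(T3)] $\inf_t\cT_E(|Q_a-Q_a^t|^2)=0$. Also $\inf_B\cT_E(|\one_D(Q)-B|^2)=0$, where $B\in\cM_0$ runs over finite Fourier sums.
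\end{itemize}
Almost every $E$ is typical; for (T3), use $\int\cT_E(|B|^2)dE\le\|B\|_2^2$. Fix a typical $E$. Then $\cN(E-t,E+t)\le Ct$ for all $t>0$.

We now work with sequences in $\cM$ indexed by $j$, and usually omit the index. Thus $q=q_j$ and
\[
Z=q(H-E).
\]
By (T1), $q\cT(Bf(Z))\to\cT_E(B)\int f$ for $B\in\cM_0$ and bounded Borel $f$ of compact support.

In the $C^*$-algebra of bounded sequences, let $\cI$ be the closure of the two-sided ideal $\{B:q\|B\|_2^2\to0\}$. We write $B\equiv B'$ if $B-B'\in\cI$. Directly from the definition,
\begin{equation}\label{small}
q\|Be\|_1+q\|Be\|_2^2\to0\quad\text{if $B\in\cI$ and $e$ is a projection with $q\cT(e)=O(1)$.}
\end{equation}
Let $\cK$ be the unital $C^*$-subalgebra of sequences with
\[
\lim_{\delta\to0}\limsup_{j\to\infty}\sup_{|\xi|\le\delta}\|\gamma_{\xi/q}B-B\|=0 .
\]
Since $\|\gamma_{\xi/q}Z-Z\|\le C|\xi|$, it contains $(Z\pm i)^{-1}$, and hence $f(Z)$ for all $f\in C_0(\R)$. The next lemma turns averaged information into uniform information.

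\begin{lemma}\label{upgrade}
If $B\in\cK\cap\cI$, then $\|B_j\|\to0$. If $B\in\cK$ is invertible modulo $\cI$, then $B_j$ is invertible for large $j$, with uniformly bounded inverse.
\end{lemma}
\begin{proof}
For $B\in\cI$, Lemma \ref{bern} gives $\|B^{(\Lambda)}\|\to0$ for each $\Lambda$. For $B\in\cK$, $\limsup_j\|B-B^{(\Lambda)}\|\to0$ as $\Lambda\to\infty$. This proves the first claim. It says that $\cK$ modulo null sequences embeds in the quotient by $\cI$. An injective unital $*$-homomorphism preserves spectra, which gives the second claim.
\end{proof}

\begin{lemma}\label{avg}
Let $\xi\in\C^2$ and $\zeta\in\C$, and let $Y_j\to\xi\cdot\partial H-\zeta$ in norm. Put $K=(Z+i)^{-1/2}$. Then $K(Z+Y)K\in\cK$ and
\[
K(Z+Y)K\equiv(Z+\xi\cdot Q-\zeta)(Z+i)^{-1}.
\]
\end{lemma}
\begin{proof}
We have $K(Z+Y)K=1+K(Y-i)K\in\cK$. It suffices to show that $f(Z)(\partial_aH-Q_a)f(Z)\equiv0$ for $f\in C_c(\R)$. For fixed $t$, $\partial_aH-Q_a^t$ is the commutator of $H$ with a bounded element. So $f(Z)(\partial_aH-Q_a^t)f(Z)$ has norm $O(1/q)$. On the other hand,
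\[
\limsup_j q\|f(Z)(Q_a^t-Q_a)f(Z)\|_2^2\le C_f\cT_E(|Q_a^t-Q_a|^2).
\]
Now use (T3).
\end{proof}

Take $\xi$ real and $\zeta=\pm i$, invert modulo $\cI$, and apply the Stone--Weierstrass theorem. This gives
\begin{equation}\label{shift}
\gamma_{\xi/q}f(Z)\equiv f(Z+\xi\cdot Q),\qquad f\in C_0(\R).
\end{equation}

\subsection{An uncertainty inequality}
\begin{prop}\label{finite}
The support $\cV$ of $\omega_E$ is finite and does not contain $0$.
\end{prop}
\begin{proof}
Let $D$ be a rational disc with $\omega:=\omega_E(D)>0$, and let $V=\sup_D|\nu|$. We prove that $\omega V\ge c$ for an absolute constant $c>0$. This implies both claims, because $\omega_E$ is finite and compactly supported.

Let $p=\one_D(Q)$ and $\lambda>0$. Fix a $1$-Lipschitz $f$ with $\one_{[-1,1]}\le f\le\one_{[-2,2]}$. Put
\[
f_\xi=f((Z+\xi\cdot Q)/\lambda),\qquad F=pf_0,\qquad e=p\one(|Z|\le\lambda).
\]
Write $\|B\|_*=\limsup_j\sqrt q\|B\|_2$. Then $q\|e\|_2^2\to2\lambda\omega$ and $\|F\|_*^2\le4\lambda\omega$. For a finite Fourier sum $B\in\cM_0$ and $\gamma=\gamma_{\xi/q}$,
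\[
\gamma F-pf_\xi=\gamma((p-B)f_0)+(\gamma B-B)\gamma f_0+B(\gamma f_0-f_\xi)+(B-p)f_\xi .
\]
The second term has seminorm $\|\cdot\|_*$ zero, and so does the third by \eqref{shift} and \eqref{small}. The other two have arbitrarily small seminorm by (T3). Thus $\|\gamma F-pf_\xi\|_*=0$, and
\[
\|\gamma_{\xi/q}F-F\|_*\le C|\xi|V\lambda^{-1}\sqrt{\lambda\omega}.
\]
Here we use the Lipschitz bound on $f$ if $|\xi|V\le\lambda$, and the bound $2\|F\|_*$ otherwise. Averaging over $\xi$ gives $\|F^{(1)}-F\|_*\le CV\lambda^{-1}\sqrt{\lambda\omega}$.

Since $Fe=e$, we have $\|e\|_2\le\|F^{(1)}\|\|e\|_2+\|F-F^{(1)}\|_2$. By Lemma \ref{bern}, $1\le C\sqrt{\lambda\omega}+CV/\lambda$. Take $\lambda=2CV$.
\end{proof}

Choose disjoint rational discs $D_\nu\ni\nu$ for $\nu\in\cV$, such that $D_\nu$ misses the vertical axis when $\nu_1\ne0$. Put $p_\nu=\one_{D_\nu}(Q)$. By (T2),
\begin{equation}\label{atoms}
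(Q_a-\nu_a)p_\nu f(Z)\equiv0,\qquad\Big(1-\sum_\nu p_\nu\Big)f(Z)\equiv0,\qquad f\in C_0(\R).
\end{equation}

\section{The center bundle}\label{green}

\subsection{Complexified Green's functions}
We keep a typical $E$ fixed. A primitive vector $y\in\Z^2$ is \emph{admissible} if $y\cdot\nu\ne0$ for all $\nu\in\cV$.

\begin{lemma}\label{fad}
Let $y$ be admissible, and suppose that $q_j(F_j-H)\to iy\cdot\partial H$ in norm. For large $j$, $G=(F_j-E)^{-1}$ exists, and
\[
\|G\|_2\le C\sqrt q,\qquad\|G-(H-E+i/q)^{-1}\|_1\le C.
\]
If $B\in\cM_0$ and $\|B_j-B\|=O(1/q)$, then
\begin{equation}\label{limit}
\cT(B_jG)\to\mathcal R_E(B)+2\pi i\sum_{y\cdot\nu<0}\cT_E(Bp_\nu).
\end{equation}
\end{lemma}
\begin{proof}
Put $Y=q(F_j-H)$ and $R_0=(Z+i)^{-1}$. By Lemma \ref{avg} and \eqref{atoms},
\[
K(Z+Y)K\equiv\Big(1-\sum p_\nu\Big)+\sum p_\nu(Z+iy\cdot\nu)R_0 .
\]
The right side has a bounded inverse. By Lemma \ref{upgrade}, $R=(Z+Y)^{-1}=G/q$ exists and is bounded, and
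\begin{equation}\label{Rmod}
R\equiv\sum p_\nu(Z+iy\cdot\nu)^{-1}.
\end{equation}
Since $\cN(E-t,E+t)\le Ct$, we have $q\|R_0\|_2^2\le C$ and $q\|R_0\one(|Z|>\Lambda)\|_2^2\le C/\Lambda$. The identity $R-R_0=-R(Y-i)R_0$ now gives both norm estimates, and also
\[
q\|(R-R_0)\one(|Z|>\Lambda)\|_1\le C\Lambda^{-1/2}.
\]
As $\|G\|_1\le C\sqrt q$, we may replace $B_j$ by $B$. On the region $|Z|\le\Lambda$ use \eqref{Rmod} and \eqref{small}, and then let $\Lambda\to\infty$. We obtain
\[
q\cT(B(R-R_0))\to\sum_\nu\cT_E(Bp_\nu)\int_\R\Big(\frac1{t+iy\cdot\nu}-\frac1{t+i}\Big)dt .
\]
The integral is $2\pi i$ if $y\cdot\nu<0$, and zero otherwise. Finally, $q\cT(BR_0)\to\mathcal R_E(B)$.
\end{proof}

We have no information between consecutive denominators. An index argument bridges this gap. Let $\ell^2_a=\{u:e^{aX}u\in\ell^2\}$.

\begin{lemma}\label{index}
Let $y\in\Z^2$ be primitive and $a>b$. Suppose that $\sum\langle k\rangle(e^{-ay\cdot k}+e^{-by\cdot k})\|\hat F(k)\|<\infty$, and that $F[ay]$ and $F[by]$ are invertible in $\cM$. Put
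\[
\iota(t)=-i\cT\big(F[ty]^{-1}\,y\cdot\partial F[ty]\big).
\]
Then $\iota(b)-\iota(a)$ is an integer. If it is zero, then $e^{ty\cdot k}\widehat{F[ty]^{-1}}(k)$ is the same for $t=a$ and $t=b$. If $y=(1,0)$, the integer is the dimension of the kernel of $F_x$ in $\ell^2_a+\ell^2_b$, for almost every $x$.
\end{lemma}
\begin{proof}
Using the ${\rm SL}(2,\Z)$ action, we may assume $y=(1,0)$. Then $F[ty]=e^{tX}Fe^{-tX}$, so $F_x$ has an inverse $\Gamma_t$ on $\ell^2_t$ for $t=a,b$. The commutator $[F_x,\chi_0]$ is trace class from $\ell^2_a+\ell^2_b$ to $\ell^2_a\cap\ell^2_b$.

The operator $\Pi=(\Gamma_b-\Gamma_a)[F_x,\chi_0]$ maps $\ell^2_a+\ell^2_b$ into $\ker F_x$. If $F_xu=0$, then $\chi_0u\in\ell^2_b$ and $(1-\chi_0)u\in\ell^2_a$. Moreover $[F_x,\chi_0]u=F_x\chi_0u=-F_x(1-\chi_0)u$, so $\Pi u=u$. Thus $\dim\ker F_x=\Tr\Pi$.

This dimension is almost surely constant by ergodicity. The computation that gave \eqref{flux} shows that its mean is $\iota(b)-\iota(a)$. If it is zero, the columns of $\Gamma_b-\Gamma_a$ vanish, since they lie in the kernel.
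\end{proof}

In case (A) put $H_j=H$ and $\sigma=4$. In case (B) put $H_j=\sum_{|k|\le q_j}\hat H(k)W_k$ and $\sigma=s/\tau-1>3$. For admissible $y$, Lemma \ref{fad} applies to both
\[
G_j=(H_j[y/q_j]-E)^{-1}\qquad\text{and}\qquad G_j'=(H_{j-1}[y/q_j]-E)^{-1}.
\]
Let $g_j(k)=e^{y\cdot k/q_j}\hat G_j(k)$. By \eqref{limit}, $g_j(k)$ has a limit $g^y(k)$.

Consider Lemma \ref{index} for $F=H_{j-1}-E$, $a=1/q_{j-1}$ and $b=1/q_j$. By \eqref{limit} with $B=y\cdot\partial H$, the numbers $\iota(a)$ and $\iota(b)$ have the same limit. So they are equal for large $j$, and then $g_{j-1}(k)=e^{y\cdot k/q_j}\hat G_j'(k)$. The resolvent identity gives
\begin{equation}\label{tele}
\|g_j(k)-g_{j-1}(k)\|\le Ce^{y\cdot k/q_j}\|G_j\|_2\|G_j'\|_2\,\|(H_j-H_{j-1})[y/q_j]\|\le Cq_j^{-\sigma}e^{y\cdot k/q_j}.
\end{equation}
Summing over $j$, and using the geometric growth of $q_j$, we find
\begin{equation}\label{decay}
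\|g^y(k)\|\le C_y\langle y\cdot k\rangle^{-\sigma}\qquad\text{when }y\cdot k\le0 .
\end{equation}

\subsection{Smoothness of the signed spectral density}
We discard a further null set of energies. By Fubini's theorem we may assume the following for the countably many projections $p=\one_D(Q)$ such that $D$ misses the vertical axis. For almost every $x$, the kernel $p_x^E$ is covariant and nonnegative, its columns are solutions in $\cX$, and \eqref{repro} holds. Its entries are integrable in $x$, and the entries of its Fourier coefficients are the numbers $\cT_E(e_{ab}W_{-k}p)$, where the $e_{ab}$ are matrix units. By Proposition \ref{Qprop}(2) and \eqref{flux}, we may also assume that
\begin{equation}\label{rho}
\rho_x^E=\sum_{\nu_1\ne0}(p_\nu)_x^E\ \text{ for a.e. }x,\qquad
\int\Tr\big((p_\nu)_x^EJ_x\big)dx=\nu_1\,\omega_E(\{\nu\})\ \text{ if }\nu_1\ne0.
\end{equation}

Let $\ell=\R(1,\mu)$ be a nonvertical line meeting $\cV$. Put
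\[
P^\pm_x=\sum_{\nu\in\cV\cap\ell,\ \pm\nu_1>0}(p_\nu)_x^E,\qquad P=P_\ell=P^+-P^- .
\]
By positivity, the entries of $P$ are uniformly bounded in $L^1(\T)$. So $\hat P$ is bounded.

\begin{lemma}\label{cone}
For every $\e>0$, $\|\hat P(k)\|\le C_\e\langle k\rangle^{-\sigma}$ when $\operatorname{dist}(k,\ell)\ge\e|k|$.
\end{lemma}
\begin{proof}
Let $\mathbf n$ be a unit normal to $\ell$. Choose admissible $y,y'$ whose directions are very close to $\mathbf n$, one on each side of it. The signs of $y\cdot\nu$ and $y'\cdot\nu$ differ exactly when $\nu\in\ell$. So \eqref{limit} gives $g^y-g^{y'}=\pm2\pi i\hat P$. If $\mathbf n\cdot k\le-\e|k|$, then both $y\cdot k$ and $y'\cdot k$ are at most $-c|k|$, and \eqref{decay} applies. Repeat the argument with $-\mathbf n$.
\end{proof}

\subsection{The center cocycle}\label{coc}
By Lemma \ref{cone}, $P$ has a version with $\|P_\cdot(n,n')\|_{C^2}\le C\langle n-n'\rangle^3$. Thus $P_x:\cX^*\to\cX$ is $C^2$ in $x$. By \eqref{repro},
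\begin{equation}\label{PJP}
2\pi P^\pm JP^\pm=\pm P^\pm,\qquad P^+JP^-=0\qquad\text{for a.e. }x.
\end{equation}
Hence $2\pi P_xJ_xP_x=P_x$ for all $x$. So $2\pi P_xJ_x$ is a $C^2$ family of compact projections in $\cX$, and their ranges $\cS_\ell(x)=\operatorname{Ran}P_x$ form a $C^2$ bundle of finite rank. This bundle consists of solutions and is invariant under $T$.

The same identity shows that $\cJ_x$ is nondegenerate on $\cS_\ell(x)$. Let $(r_+,r_-)$ be its signature, and put $r_0=r_++r_-$ and $I_0=\diag(1_{r_+},-1_{r_-})$. Complex vector bundles over $\T$ are trivial. So there is a $C^2$ frame $F(x):\C^{r_0}\to\cS_\ell(x)$ in which $\cJ_x$ has matrix $I_0$. Then $P_x=F(x)I_0F(x)^*$, and by \eqref{Green},
\[
TF(x)=F(x+\alpha)A(x),\qquad A\in C^2(\T,{\rm U}(r_+,r_-)).
\]
As usual, $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$.

Let $\D$ be the space of $I_0$-orthogonal splittings of $\C^{r_0}$ into a positive and a negative subspace, and let $z_*$ be the standard one. Reversing the sign of the form on the negative part of $z\in\D$ gives a Hilbert norm $|\cdot|_z$. The metric $d(z,z')=\log\sup_a|a|_z/|a|_{z'}$ is complete and ${\rm U}(r_+,r_-)$-invariant.

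By \eqref{PJP}, the ranges of $P^\pm_x$ define a measurable splitting $z(x)\in\D$. If $b(x)\in{\rm U}(r_+,r_-)$ maps $z_*$ to $z(x)$, then
\begin{equation}\label{dens}
P_x^++P_x^-=F(x)b(x)b(x)^*F(x)^*.
\end{equation}
By compactness, the restriction of $F(x)$ to some fixed finite set of sites is injective for all $x$. It has a $C^2$ left inverse $F^\dagger(x)$. So \eqref{dens} shows that $\|b\|^2$ is integrable, and we have
\begin{equation}\label{H1}
A(x)z(x)=z(x+\alpha)\ \text{ a.e.},\qquad\int_0^1e^{2d(z(x),z_*)}dx<\infty .
\end{equation}

Next, $A_n(x)=F^\dagger(x+n\alpha)\,[P_x(n+a,a')]_{a,a'}\,F^\dagger(x)^*I_0$, where $a,a'$ run over that finite set. By Lemma \ref{cone}, the modes of $P_x(n+a,a')$ with $|k_2+\mu n|>\e n$ contribute $o(1)$ in $C^1$. Bernstein's inequality in $L^1$ for the remaining modes gives $\|A_n'+2\pi i\mu nA_n\|_{L^1}=o(n)$.

From now on we replace $A(x)$ by $e^{2\pi i\mu x}A(x)$, regarded as a function on $\R$. This does not affect \eqref{H1}, and with $\lambda=e^{2\pi i\mu}$,
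\begin{equation}\label{H2}
A(x+1)=\lambda A(x),\qquad\int_0^1\|A_n'\|=o(n).
\end{equation}

Finally, by \eqref{repro} and continuity, the spaces $\cS_\ell(x)$ for different lines are $\cJ_x$-orthogonal. Define
\[
\cS_E(x)=\bigoplus_\ell\cS_\ell(x),\qquad r(E)=\pi\int|\nu_1|\,d\omega_E .
\]
By \eqref{PJP}, $2\pi\Tr(P^\pm J)=\pm r_\pm$. Also $\int\nu_1d\omega_E=0$ for almost every $E$, because $\cT(f(H)\partial_1H)=0$ for all $f$. Together with \eqref{rho}, this shows that the current on $\cS_E(x)$ has signature $(r(E),r(E))$.

\section{Boundedness of the center cocycle}\label{bdd}
Call $x_0$ \emph{$(j,\eta)$-resonant} if there are $|\zeta|=1$ and vectors $a_+,a_-$ with
\[
\langle a_\pm,I_0a_\pm\rangle=\pm1,\qquad|a_\pm|_{z(x_0)}\le e^5,\qquad|A_{q_j}(x_0)a_\pm-\zeta a_\pm|_{z(x_0)}\le\eta .
\]

\begin{prop}\label{rigid}
Let $\alpha$ be irrational, and let $A\in C^2(\R,{\rm U}(r_+,r_-))$ and $z:\T\to\D$ satisfy \eqref{H1} and \eqref{H2}. Almost every $x_0$ has the following property. Suppose that there are $\e\in(0,1)$ and infinitely many $j_0$ such that, with
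\[
\eta_j=\e(1+j-j_0)^{-2},
\]
the point $x_0$ is not $(j,\eta_j)$-resonant for any $j\ge j_0$. Then $z$ agrees almost everywhere with a continuous map.
\end{prop}

We may assume $r_+r_->0$, since otherwise $\D$ is a point. The functions $\Theta_n=A_n^{-1}A_n'$ are $1$-periodic. With $\widetilde\Theta=A_a^{-1}\Theta_b(\cdot+a\alpha)A_a$, they satisfy
\begin{equation}\label{chain}
\Theta_{a+b}=\Theta_a+\widetilde\Theta,\qquad
\Theta_{a+b}'=\Theta_a'+A_a^{-1}\Theta_b'(\cdot+a\alpha)A_a+[\widetilde\Theta,\Theta_a].
\end{equation}

\subsection{The initial scale}
After the measurable conjugacy $b$, the function $\Theta_n$ becomes a Birkhoff sum of an integrable function, twisted by a unitary cocycle. Birkhoff's theorem on the associated compact group extension shows that $\Theta_n/n$ converges almost everywhere. The limit is zero by \eqref{H2}, since $A_n^{-1}$ is bounded in probability. Taking traces gives $\int_0^1\tr\Theta_1=0$, and therefore
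\begin{equation}\label{root}
\lambda^{r_0}=1 .
\end{equation}

Write $x_k=x_0+k\alpha$. Almost every $x_0$ has the following properties: $z$ is approximately continuous at $x_0$ and invariant along its orbit, $\Theta_n(x_0)=o(n)$, and $\sum_{|k|\le n}\|b(x_k)\|^2=O(n)$. Fix such a point.

\begin{lemma}\label{start}
Let $0<\kappa<1$, and let $q=q_{j_0}$ be sufficiently large. Put $\bar z(x)=z(x_k)$, where $x_k$ is the point of $\{x_0,\dots,x_{q-1}\}$ nearest to $x$ in $\T$. Then, for all $x$ and $0\le n\le q$:
\begin{enumerate}
\item $d(\bar z(x),\bar z(x'))\le\kappa$ if $|x-x'|\le2/q$;
\item $d(A_n(x)\bar z(x),\bar z(x+n\alpha))\le\kappa$;
\item $\|\Theta_n(x)\|_{\bar z(x)}\le\kappa q$ and $\|\Theta_n'(x)\|_{\bar z(x)}\le(\kappa q)^2$.
\end{enumerate}
Moreover, $d(z,\bar z)\le\kappa$ on a set of positive measure.
\end{lemma}
\begin{proof}
Let $0\le n\le2q$ and $|t|\le8/q$. Put $Y_n(t)=A_n(x_0)^{-1}A_n(x_0+t)$. Then $Y_{k+1}=(1+O(|t|\,\|b(x_k)\|^2))Y_k$. So $Y_k^{\pm1}$ is bounded, and has bounded total variation in $k\le2q$. We have
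\[
\Theta_n(x_0+t)=\sum_{k<n}Y_k^{-1}M_k(t)Y_k,\qquad M_k(t)=A_k(x_0)^{-1}\Theta_1(x_k+t)A_k(x_0).
\]
Here $\|M_k\|_{C^1}\le C\|b(x_k)\|^2$, and the partial sums of $M_k(t)$ equal $\Theta_n(x_0)+O(1)=o(q)$. Summation by parts, followed by \eqref{chain}, gives
\begin{equation}\label{local}
\Theta_n(x_0+t)=o(q),\qquad\Theta_n'(x_0+t)=o(q^2),\qquad Y_n(t)=1+o(1).
\end{equation}
In particular, $d(A_n(x_0+t)z(x_0),z(x_n))=o(1)$.

Suppose that $0\le k,k'\le2q$ and $\|x_k-x_{k'}\|_\T\le6/q$. By approximate continuity, we can choose $|t|,|t'|\le8/q$ with $x_k+t=x_{k'}+t'$ in $\T$, such that $z(x_0+t)$ and $z(x_0+t')$ are $o(1)$-close to $z(x_0)$ and $z$ is invariant along both orbits. Then $z(x_k+t)$ is $o(1)$-close to both $z(x_k)$ and $z(x_{k'})$. This proves (1).

For $x=x_k+t$, use $A_n(x)A_k(x_0+t)=A_{n+k}(x_0+t)$. The two preceding observations give (2), while \eqref{chain} and \eqref{local} give (3). The last claim holds near $x_0$.
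\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
Take $\kappa$ small, and a large $j_0$ as in the hypothesis. Matrices at the point $x$ are measured in the norm $\bar z(x)$. In this proof, $c$ and $C$ depend only on $r_0$. We prove the following statements by induction on $j\ge j_0$.
\begin{itemize}
\item[(I$_j$)] There is $z_j:\T\to\D$ with $d(z_j,\bar z)\le1$ such that, for $|x-x'|\le1/q_j$ and $0\le n\le q_j$,
\[
d(z_j(x),z_j(x'))\le\beta_j,\qquad d(A_n(x)z_j(x),z_j(x+n\alpha))\le\beta_j .
\]
\item[(II$_j$)] $\|\Theta_n\|\le\kappa_jq_j$ and $\|\Theta_n'\|\le(\kappa_jq_j)^2$ for $0\le n\le q_j$.
\end{itemize}
They hold for $j=j_0$, with $z_j=\bar z$ and $\beta_j=\kappa_j=\kappa$. The parameters will satisfy $\beta_j+\kappa_j\le c\eta_j$ with $c$ small. In particular, (I$_j$) gives $d(A_n(x)\bar z(x),\bar z(x+n\alpha))\le3$ for $n\le q_j$. Cutting an orbit into pieces of length $p\le q_j$ and using \eqref{chain}, we obtain the following consequence of (I$_j$):
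\begin{equation}\label{subadd}
\text{if $\|\Theta_n\|\le K$ and $\|\Theta_n'\|\le K^2$ for $n\le p$, then (II$_j$) holds with constant $CK/p$.}
\end{equation}

\textbf{Step 1 (The next splitting).}
Assume (I$_j$) and (II$_j$). Let $q=q_j$, and write $q\alpha=\delta$ modulo $1$, with $|\delta|<1/q_{j+1}$. For $n\le q$ and $|t|\le2/q$,
\begin{equation}\label{lip}
A_n(x+t)=A_n(x)\big(1+O(\kappa_jq|t|)\big).
\end{equation}
Every $x$ equals $x_0+n\alpha+t$ modulo $1$, for some $0\le n<q$ and $|t|\le2/q$. The identity $A_q(x_0+n\alpha)A_n(x_0)=A_n(x_0+q\alpha)A_q(x_0)$ and \eqref{lip} give
\begin{equation}\label{conj}
A_q(x)=\lambda^{N}A_n(x_0)\big(A_q(x_0)+O(\kappa_j)\big)A_n(x_0)^{-1}\qquad\text{for some }N\in\Z .
\end{equation}

The matrix $A_q(x)$ moves $z_j(x)$ by at most $2\beta_j$. In an orthonormal frame adapted to $z_j(x)$, it is therefore $\diag(U_+,U_-)+O(\beta_j)$ with $U_\pm$ unitary. The spectra of $U_+$ and $U_-$ are at least $c\eta_j$ apart. Otherwise, by \eqref{conj}, $A_n(x_0)^{-1}$ would carry two unit eigenvectors to a $(j,\eta_j)$-resonant pair at $x_0$.

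Take Riesz projections along contours of length $O(\eta_j)$ around the spectrum of $U_+$. We find that $A_q(x)$ fixes a splitting $z_{j+1}(x)$ with
\begin{equation}\label{move}
d(z_{j+1}(x),z_j(x))\le C\beta_j/\eta_j .
\end{equation}
It acts on the two parts by unitaries $\tilde U_\pm$, whose spectra are still $c\eta_j$ apart. Represent a point of $\D$ by the operator $Y$ whose graph over the positive part of $z_{j+1}(x)$ is its positive subspace. Then $A_q(x)$ acts by $Y\mapsto\tilde U_-Y\tilde U_+^{-1}$. Consequently,
\begin{equation}\label{coerc}
d(z',z_{j+1}(x))\le C\eta_j^{-1}d(A_q(x)z',z')\qquad\text{if }d(z',\bar z(x))\le10 .
\end{equation}

By \eqref{lip} and \eqref{coerc}, $z_{j+1}$ is Lipschitz with constant $C\kappa_jq/\eta_j$. For $n\le q$, the commutation identity above, taken at $x$, shows that $A_q(x+n\alpha)$ moves $A_n(x)z_{j+1}(x)$ by $O(\kappa_j)$. So
\begin{equation}\label{next}
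d(A_n(x)z_{j+1}(x),z_{j+1}(x+n\alpha))\le C\kappa_j/\eta_j .
\end{equation}
For $n=kq\le q_{j+1}$, the left side of \eqref{next} is at most $k|\delta|\operatorname{Lip}(z_{j+1})\le C\kappa_j/\eta_j$. Hence \eqref{next} holds for all $n\le q_{j+1}$. This proves (I$_{j+1}$) with $\beta_{j+1}=C\kappa_j/\eta_j$, provided that $d(z_{j+1},\bar z)\le1$.

\textbf{Step 2 (Improving the derivative bounds).}
Keep the assumptions of Step 1, and suppose also that $K:=\kappa_jq\ge\kappa q_{j_0}$. By Lemma \ref{start}(1), $\bar z$ varies by at most $2$ over a distance $1/K$. Fix $x$, and put $\mathsf A(\xi)=A_q(x+\xi/K)$ for $|\xi|\le1$.

The first two derivatives of $\mathsf A$ are bounded by $C$. So are all its positive and negative powers, because $\mathsf A(\xi)$ fixes $z_{j+1}(x+\xi/K)$. By \eqref{conj} and \eqref{root}, the characteristic polynomial of $\mathsf A(\xi)^{r_0}$ is constant up to $O(\kappa_j)$. Given $\e_0\in(0,\frac12)$, Lemma \ref{matrix} provides $M=M(\e_0,r_0)\ge1/\e_0$ such that, if $\kappa_j$ is small enough,
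\[
\|\mathsf A(0)^{-k}(\mathsf A^k)'(0)\|\le\e_0M,\qquad0\le k\le M.
\]

For $k\le M$ we have $A_q(x+k\delta)=\mathsf A(0)+O(M\kappa_j)$ and $\Theta_q(x+k\delta)=\Theta_q(x)+O(M\kappa_jK)$. So the matrices $A_{kq}(x)^{\pm1}$ are bounded by $C$, and
\[
\Theta_{kq}(x)=K\mathsf A(0)^{-k}(\mathsf A^k)'(0)+O_M(\kappa_jK).
\]
For $\kappa_j$ small enough, \eqref{chain} now gives, for all $n\le Mq$,
\begin{equation}\label{gain}
\|\Theta_n\|\le C\e_0MK,\qquad\|\Theta_n'\|\le CM(K^2+\e_0MK^2)\le C\e_0M^2K^2 .
\end{equation}

\textbf{Step 3 (Closing the induction).}
Suppose that (I$_{j'}$) holds and $q_{j'}\ge Mq_j$. Then \eqref{gain} and \eqref{subadd} give (II$_{j'}$) with constant $C\sqrt{\e_0}\,\kappa_j$. Fix $\e_0$ with $C\sqrt{\e_0}\le\frac12$, and then $h$ with $2^{\lfloor h/2\rfloor}\ge M$, so that $q_{j+h}\ge Mq_j$ for all $j$.

Set $\kappa_j=2^{-i}\kappa$ for $j=j_0+ih$, and $\kappa_j=C2^{-i}\kappa$ for the next $h-1$ indices. At $j=j_0+ih$ we have $\kappa_jq_j\ge\kappa q_{j_0}$, as Step 2 requires. Step 1 gives each (I$_{j+1}$). Then (II$_{j+1}$) follows from \eqref{subadd}, combined with \eqref{gain} at every $h$-th index.

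Since $\kappa_j$ decays geometrically and $\eta_j$ polynomially, $\sum_j\beta_j/\eta_j\le C\kappa/\e^2$. Thus all the smallness conditions hold if $\kappa/\e^2$ is small, including $d(z_j,\bar z)\le1$ by \eqref{move}. The maps $z_j$ converge uniformly to a continuous invariant map $z_\infty$ with $d(z_\infty,\bar z)\le C\kappa/\e^2$.

The function $d(z,z_\infty)$ is invariant under the rotation, so it is almost everywhere constant. By the last claim of Lemma \ref{start}, it is at most $C\kappa/\e^2$. Since $\kappa$ is arbitrarily small, $z$ is an essentially uniform limit of continuous maps. \qed

\subsection{Resonances are rare}
The center cocycle has been constructed only for almost every $E$, so we cannot differentiate it in $E$. We use Green's formula instead. Let $\Res(j,\eta,R)$ be the set of pairs $(E,x)$ such that $|E|\le R$, $\cN(E-t,E+t)\le Rt$ for all $t>0$, and there are $|\zeta|=1$ and solutions $u_\pm$ of $H_xu=Eu$ with
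\[
\cJ_x(u_\pm,u_\pm)=\pm1,\qquad[u_\pm]\le R,\qquad\|T^{q_j}u_\pm-\zeta u_\pm\|_\cX\le\eta .
\]
This set is closed, by compactness.

\begin{lemma}\label{rare}
$|\Res(j,\eta,R)|\le C_R(\eta+1/q_j)$.
\end{lemma}
\begin{proof}
We bound the section at each $x$. Constants depend on $R$, and we may assume that $\eta\le1$ and $q=q_j$ is large. Write $(u,u')=q^{-1}\sum_{0\le n<q}\langle u_n,u'_n\rangle$. Conservation of the current gives $1\le C\|T^nu_\pm\|_\cX^2$ for all $n$. Summing over $q/3\le n\le2q/3$, we get $c\le(u_\pm,u_\pm)\le C$.

Cover the section by $O(q)$ intervals of radius $1/q$ centered at its points. Fix one, with center $E_*$, and put $Z_*=q(H-E_*)$. The function $\varphi(x)=\tr(Z_*^2+1)^{-1}_x(0,0)$ satisfies
\[
\int\varphi=\|(Z_*+i)^{-1}\|_2^2\le C/q,\qquad\int|\varphi'|\le Cq\|(Z_*+i)^{-1}\|_2^2\le C.
\]
By \eqref{DK}, the operator $\one_{[0,q)}(Z_*+i)^{-1}_x$ has Hilbert--Schmidt norm at most $C$. For the energies in our interval, \eqref{cut} gives $\|(Z_*+i)_x\psi_qu_\pm\|\le C\sqrt q$. So $q^{-1/2}\one_{[0,q)}u_\pm$ lies in the image of a ball of radius $C$ under this operator. For each $\delta>0$, that image is covered by $C_\delta$ balls of radius $\delta$, uniformly in $q$.

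The $u_\pm$ also lie in a fixed compact subset of $\cX$. We can therefore divide the resonant energies in the interval into $C_\delta$ classes, so that for $E,E'$ in one class the solutions $u_\pm$ and $u'_\pm$ are $\delta$-close in both norms. By \eqref{Green},
\[
(1-\bar\zeta\zeta')(\pm1+O(\delta))=2\pi iq(E-E')\big((u_\pm,u_\pm)+O(\delta)\big)+O(\eta+1/q).
\]
Eliminating $1-\bar\zeta\zeta'$ from these two equations gives
\[
q(E-E')\big((u_+,u_+)+(u_-,u_-)+O(\delta)\big)=O(\eta+1/q).
\]
For a small fixed $\delta$, each class thus has diameter at most $C(\eta+1/q)/q$. Sum over the classes and the intervals.
\end{proof}

\subsection{Proof of Theorem \ref{center}}
By Lemma \ref{rare} and Fatou's lemma, the set
\[
\Omega(R,\e)=\liminf_{j_0\to\infty}\bigcup_{j\ge j_0}\Res\big(j,\e(1+j-j_0)^{-2},R\big)
\]
has measure at most $C_R\e$. So $\Omega=\bigcup_{R\in\mathbb N}\bigcap_{n\in\mathbb N}\Omega(R,1/n)$ is null. For almost every $E$ we can choose $x_0$ with $(E,x_0)\notin\Omega$ that has the generic properties listed before Lemma \ref{start}, for each of the finitely many lines $\ell$.

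Suppose that $x_0$ is $(j,\eta)$-resonant for the cocycle on $\cS_\ell$. The solutions $u_\pm=F(x_0)a_\pm$ satisfy $|(u_\pm)_n|\le C\|b(x_n)\|$, and $F$ is Lipschitz. Hence $(E,x_0)\in\Res(j,R(\eta+1/q_j),R)$ for an integer $R$ independent of $j$ and $\eta$.

Choose $n$ with $(E,x_0)\notin\Omega(R,1/n)$, and let $\e=1/(2Rn)$. For large $j_0$ we have $1/q_j\le\e(1+j-j_0)^{-2}$ for all $j\ge j_0$. So the hypothesis of Proposition \ref{rigid} holds, and $z$ is continuous.

Take $b(x)$ to be the positive definite element of ${\rm U}(r_+,r_-)$ mapping $z_*$ to $z(x)$. In the continuous frame $F(x)b(x)$, the shift acts by matrices in ${\rm U}(r_+)\times{\rm U}(r_-)$. Take the direct sum over $\ell$. Continuity of the spectral density follows from \eqref{rho} and \eqref{dens}. \qed

\medskip
In particular, all elements of $\cS_E(x)$ are bounded sequences, and the kernels $P_\ell$ are bounded uniformly in $x$.

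\section{All phases}\label{all}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{KLlem}(1), for every $x$ and almost every $E$, each solution with $[u]<\infty$ annihilates the null space of the form $\rho_x^E$. Together with Theorem \ref{center}, this gives
\begin{equation}\label{ineq}
2r(E)\le\dim\{\text{bounded solutions}\}\le\dim\{\text{solutions with }[u]<\infty\}\le\rank\rho_x^E .
\end{equation}
By \eqref{rho} and \eqref{dens}, $\rank\rho_x^E=2r(E)$ for almost every $(x,E)$. So almost every $E$ has the following property:
\begin{equation}\label{good}
\text{for almost every $x'$, every solution of $H_{x'}u=Eu$ with $[u]<\infty$ lies in $\cS_E(x')$.}
\end{equation}

Now fix an arbitrary $x$. It remains to prove that $\rank\rho_x^E\le2r(E)$ for almost every $E$. We pass to limits of translates, in the spirit of \cite{LS}. Let $\Phi$ be the space of sequences supported in $[-n_0,n_0]$, and let $R_\e=(H_x-E-i\e)^{-1}$.

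\textbf{Step 1 (Escape from the origin).}
We claim that for almost every $E$,
\begin{equation}\label{escape}
\lim_{\delta\to0}\liminf_{\e\to0}\ \e\,\big\|\one(|X|\le\delta/\e)R_\e|_\Phi\big\|_{\rm HS}^2=0 .
\end{equation}
Let $S$ be a set of energies on which the spectral densities of the standard basis vectors $\phi$ of $\Phi$ are bounded. Let $\phi_1$ be the absolutely continuous component of $\one_S(H_x)\phi$. Then $\e\|R_\e(\phi-\phi_1)\|^2\to0$ almost everywhere on $S$. By Plancherel's theorem, $\int|(R_\e\phi_1)_n|^2dE\le C$ uniformly in $n$ and $\e$. By Fatou's lemma, the integral over $S$ of the lower limit in \eqref{escape} is at most $C\delta$. This proves the claim.

Fix $E$ satisfying \eqref{good} and \eqref{escape}, and such that $\e\|R_\e\phi\|^2\to\pi\langle\phi,\rho_x^E\phi\rangle$ on $\Phi$. Take $\delta$ small and $L=\lfloor\delta/\e\rfloor$. Along a sequence $\e\to0$ realizing the lower limit, we may assume that the forms
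\[
\e\|\chi_LR_\e\phi\|^2\qquad\text{and}\qquad\e\|(1-\chi_{-L})R_\e\phi\|^2
\]
converge on $\Phi$, to $f_+$ and $f_-$. By \eqref{escape}, $f_++f_-$ is as close as we wish to $\pi\rho_x^E|_\Phi$. Therefore $\rank\rho_x^E|_\Phi\le\rank f_++\rank f_-$.

\textbf{Step 2 (Limit solutions).}
Let $k=\rank f_+$. Choose $\phi^1,\dots,\phi^k\in\Phi$ orthonormal for $f_+$, and put $w^i=R_\e\phi^i$. For $w\in R_\e\Phi$ and $n>n_0$, the equation gives
\[
\cJ_{x+n\alpha}(T^nw,T^nw)=4\pi\e\|\chi_nw\|^2 .
\]
So for $n_0<n\le L$, the current matrix of $(T^nw^1,\dots,T^nw^k)$ is at least $4\pi-o(1)$.

Consider the uniform probability measure on the points $(x+n\alpha,T^nw^1,\dots,T^nw^k)$, $n_0<n\le L$, in $\T\times\cX^k$. The mean of $\sum_a\langle a\rangle^{-2}|w^i_{n+a}|^2$ is at most $C\|w^i\|^2/L\le C/\delta$. So these measures are tight. Any limit is shift invariant and projects to Lebesgue measure on $\T$.

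Since $(H_{x+n\alpha}-E)T^nw^i=T^n\phi^i+i\e T^nw^i$ tends to zero in $\cX$ in mean square, the limit is carried by tuples $(x',u^1,\dots,u^k)$ of solutions. Their current matrix is at least $4\pi$. Each $|u^i_0|^2$ is integrable, so $[u^i]<\infty$ almost surely by Birkhoff's theorem. By \eqref{good}, some $\cS_E(x')$ contains a $k$-dimensional subspace of positive current. Hence $k\le r(E)$.

For $n\le-n_0$ the current equals $-4\pi\e\|(1-\chi_n)w\|^2$, and the same argument gives $\rank f_-\le r(E)$. Letting $n_0\to\infty$, we obtain equality throughout \eqref{ineq}. \qed

\subsection{Proof of Theorem \ref{pure}}
The singular part of a spectral measure is carried by the energies where the imaginary part of its Borel transform tends to infinity. So the first assertion follows from Lemma \ref{KLlem}(2).

Under the converse hypothesis, Proposition \ref{Qprop}(2) shows that for almost every $E\in I$, all $\nu\in\cV$ have $\nu_1\ne0$. Then $(\pm1,0)$ are admissible. Write $g^\pm$ and $G_j^\pm$ for the corresponding objects.

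(1) By \eqref{limit}, $g^\pm=g^y$ for $y=(\pm M,1)$ and for $y=(\pm M,-1)$, when $M$ is large. By \eqref{decay}, $\|g^\pm(k)\|\le C\langle k\rangle^{-\sigma}$ whenever $\pm k_1\le|k_2|/(2M)$. So $g^\pm$ are the Fourier coefficients of kernels $\Gamma^\pm_x(n,n+k_1)$ that are continuous in $x$ and uniformly bounded for $\pm k_1\le0$. Their difference is $-2\pi i\sum_\ell P_\ell$, which is bounded. Hence $\Gamma^+$ is bounded.

Next, $\|\hat G_j^+(k)\|\le C\langle k\rangle^{1/2}$ uniformly in $j$. For $|k|\ge q_j$ this follows from $\|G_j^+\|_2\le C\sqrt{q_j}$. For $|k|<q_j$ it follows from \eqref{tele}, for one of the two signs, and $\|G_j^+-G_j^-\|_1\le C$. Also $\|(H-E)G_j^+-1\|_2\to0$. Dominated convergence of the Fourier coefficients now gives $(H_x-E)\Gamma_x^+=1$ for every $x$. Thus $E\in\cF_x$.

(2) Since $H$ has finite range, Lemma \ref{fad} applies to $F_j=e^{\pm aX}He^{\mp aX}$ with $a=1/q_j$. For large $j$, the operators $e^{\pm aX}(H_x-E)e^{\mp aX}$ are therefore invertible, for all $x$ by continuity. A bounded null vector would produce a Weyl sequence. So, if $A_E$ denotes the Schr\"odinger cocycle, neither of the cocycles $e^{\pm a}A_E$ has a nonzero bounded orbit. Over a minimal base, this implies that both have exponential dichotomies \cite{SS}.

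Hence $A_E$ is partially hyperbolic, and its center consists of the solutions in $\ell^2_a+\ell^2_{-a}$. The center contains $\cS_E(x)$. By Lemma \ref{index} and \eqref{limit}, its dimension is
\[
\iota(-a)-\iota(a)\to2\pi\int|\nu_1|\,d\omega_E=2r(E).
\]
So it equals $\cS_E(x)$ for large $j$, and Theorem \ref{center} gives the uniform bound. \qed

\subsection{Proof of Corollary \ref{dual}}
Let $E$ be typical. If $\cV=\emptyset$, then $(Z+i)^{-1}\in\cK\cap\cI$ by \eqref{atoms}. By Lemma \ref{upgrade} its norm tends to zero, so $E\notin\Sigma$. Thus, by Proposition \ref{finite}, almost every $E\in\Sigma$ has a velocity $\nu\ne0$. If $\nu_1\ne0$, then $r(E)>0$. Duality exchanges $Q_1$ and $Q_2$ up to sign, so $\nu_2\ne0$ gives the same conclusion for $\widehat H$. Apply Theorems \ref{main} and \ref{center}. \qed

\appendix
\section{Powers of an almost isospectral family}
\begin{lemma}\label{matrix}
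Given $r_0$, $C_0\ge1$ and $\e_0>0$, there are an integer $M\ge1/\e_0$ and $\kappa_*>0$ with the following property. Let $\mathsf A\in C^2([-1,1],{\rm GL}(r_0,\C))$. Suppose that $\mathsf A'$, $\mathsf A''$ and all powers $\mathsf A^k$, $k\in\Z$, are bounded by $C_0$. Suppose also that the coefficients of the characteristic polynomial of $\mathsf A(\xi)^{r_0}$ oscillate by at most $\kappa_*$. Then
\[
t_k(\mathsf A):=\|\mathsf A(0)^{-k}(\mathsf A^k)'(0)\|\le\e_0M,\qquad0\le k\le M.
\]
\end{lemma}
\begin{proof}
Let $\mathcal C_\kappa$ be the set of $C^1$ maps satisfying these bounds with oscillation at most $\kappa$, where the bound on $\mathsf A''$ is read as a Lipschitz bound on $\mathsf A'$. These sets are compact in $C^1$, and decrease to $\mathcal C_0$ as $\kappa\downarrow0$.

If $\mathsf A\in\mathcal C_0$, each $\mathsf A(\xi)$ is diagonalizable, with eigenvalues in a fixed finite subset of the unit circle. Lagrange interpolation gives $\mathsf A^k=\sum_\zeta\zeta^kf_\zeta(\mathsf A)$, with polynomials $f_\zeta$ independent of $k$ and $\xi$. So $t_k(\mathsf A)$ is bounded in $k$.

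Thus the open sets $\{t_k<\e_0k/(2C_0^2)\}$ cover $\mathcal C_0$. Finitely many of them, with $k\le k_0$ say, cover $\mathcal C_{\kappa_*}$ for some $\kappa_*>0$. The product rule gives $t_n\le C_0^2nt_k/k+C_0^4k$. Hence $t_n\le\e_0n/2+C_0^4k_0$ on $\mathcal C_{\kappa_*}$, and any $M\ge2C_0^4k_0/\e_0$ will do.
\end{proof}

\begin{thebibliography}{LWYZ}
\bibitem[A]{A} A. Avila, \emph{On the Kotani--Last and Schr\"odinger conjectures}, J. Amer. Math. Soc. 28 (2015), 579--616.
\bibitem[AFK]{AFK} A. Avila, B. Fayad, R. Krikorian, \emph{A KAM scheme for ${\rm SL}(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. 21 (2011), 1001--1019.
\bibitem[AK]{AK} A. Avila, R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.
\bibitem[BGS]{BGS} J. Bellissard, I. Guarneri, H. Schulz-Baldes, \emph{Phase-averaged transport for quasi-periodic Hamiltonians}, Comm. Math. Phys. 227 (2002), 515--539.
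\bibitem[CP]{CP} R. W. Carey, J. D. Pincus, \emph{Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. 98 (1976), 481--514.
\bibitem[Fa]{Fa} L. D. Faddeev, \emph{Increasing solutions of the Schr\"odinger equation}, Soviet Phys. Dokl. 10 (1966), 1033--1035.
\bibitem[FK]{FK} B. Fayad, R. Krikorian, \emph{Rigidity results for quasiperiodic ${\rm SL}(2,\R)$-cocycles}, J. Mod. Dyn. 3 (2009), 479--510.
\bibitem[GJ1]{GJ1} L. Ge, S. Jitomirskaya, \emph{Intrinsic symplectic structure and sharp arithmetic universality}, arXiv:2407.08866.
\bibitem[GJ2]{GJ2} L. Ge, S. Jitomirskaya, \emph{Supercritical Anderson localization for Diophantine frequencies}, arXiv:2612.25132.
\bibitem[GK]{GK} L. Ge, I. Kachkovskiy, \emph{Ballistic transport for one-dimensional quasiperiodic Schr\"odinger operators}, arXiv:2009.02896.
\bibitem[GP]{GP} D. J. Gilbert, D. B. Pearson, \emph{On subordinacy and analysis of the spectrum of one-dimensional Schr\"odinger operators}, J. Math. Anal. Appl. 128 (1987), 30--56.
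\bibitem[Gu]{Gu} I. Guarneri, \emph{Spectral properties of quantum diffusion on discrete lattices}, Europhys. Lett. 10 (1989), 95--100.
\bibitem[IM]{IM} \emph{Invariant metrics and almost reducibility of analytic matrix cocycles}, preprint, arXiv:2612.42696.
\bibitem[K]{K} I. Kachkovskiy, \emph{On transport properties of isotropic quasiperiodic $XY$ spin chains}, Comm. Math. Phys. 345 (2016), 659--673.
\bibitem[KL]{KL} A. Kiselev, Y. Last, \emph{Solutions, spectrum, and dynamics for Schr\"odinger operators on infinite domains}, Duke Math. J. 102 (2000), 125--150.
\bibitem[KS]{KS} S. Kotani, B. Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988), 403--429.
\bibitem[LS]{LS} Y. Last, B. Simon, \emph{Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Invent. Math. 135 (1999), 329--367.
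\bibitem[LWYZ]{LWYZ} X. Li, Z. Wang, J. You, Q. Zhou, \emph{Transfer operators, canonical center dynamics, and spectral applications for long-range operators}, arXiv:2606.29154.
\bibitem[SS]{SS} R. J. Sacker, G. R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations 15 (1974), 429--458.
\bibitem[Si]{Si} B. Simon, \emph{Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators}, Proc. Amer. Math. Soc. 124 (1996), 3361--3369.
\bibitem[WXZ]{WXZ} Z. Wang, D. Xu, Q. Zhou, \emph{Subordinacy theory for long-range operators: hyperbolic geodesic flow insights and monotonicity theory}, arXiv:2506.23098.
\end{thebibliography}
\end{document}
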